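\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{The exact values of the top and bottom eigenvalues of regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all possibilities for the part of the spectrum of a connected bipartite $d$-regular graph that lies outside the Ramanujan interval. For each $d\ge 3$ and each even monic integer polynomial $P$ with all roots in $(-d,d)$, there are such graphs, of arbitrarily large girth, whose eigenvalues are $\pm d$, the roots of $P$, and further numbers of absolute value less than $2\sqrt{d-1}$. It follows that the nontrivial eigenvalues of $d$-regular Ramanujan graphs are exactly the algebraic integers with all conjugates in $[-2\sqrt{d-1},2\sqrt{d-1}]$. For general $d$-regular graphs we find all values beyond the Ramanujan bound of the smallest eigenvalue, and of the largest absolute value of a nontrivial eigenvalue. The corresponding limit points were found by Alon and Wei and by Dong and McKenzie.
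\end{abstract}

\section{Introduction}

Let $G$ be a finite simple $d$-regular graph on $n$ vertices, where $d\ge3$. Write $\chi_G(t)$ for the characteristic polynomial of its adjacency matrix and $\lambda_1(G)\ge\dots\ge\lambda_n(G)$ for the roots. The eigenvalues $\pm d$ are called trivial, and $\lambda(G)$ denotes the largest absolute value of a nontrivial one. The graph is Ramanujan if $\lambda(G)\le 2\sqrt{d-1}$, which by the Alon--Boppana bound \cite{Ni} is asymptotically optimal. Infinite families of Ramanujan graphs were constructed in \cite{LPS,Ma} for special degrees, and they exist for every degree, both bipartite \cite{MSS1,MSS4} and non-bipartite \cite{HMY}.

What can the spectrum of a $d$-regular graph look like beyond this bound? Answering a question of Sarnak, Alon and Wei \cite{AW} showed that every point of $[2\sqrt{d-1},d]$ is a limit of second eigenvalues, and proved a similar result for the smallest eigenvalue. They conjectured that $\lambda_2,\dots,\lambda_k$ can approach any non-increasing sequence in this interval, and this was proved by Dong and McKenzie \cite{DM}.

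These theorems describe the closure of the set of possible values, but not the set itself. An eigenvalue of a graph is a totally real algebraic integer, and all its conjugates are eigenvalues of the same multiplicity. Estes \cite{Es} proved that every totally real algebraic integer is an eigenvalue of some graph, and Salez \cite{Sa} showed that trees suffice. Their constructions control neither the degrees nor the other eigenvalues. Our main result states that for bipartite regular graphs any collection of eigenvalues allowed by conjugation and by symmetry can be prescribed exactly, while \emph{all} the other nontrivial eigenvalues satisfy the Ramanujan bound.

\begin{theo}\label{t:main}
Let $d\ge3$ and let $P\in\Z[t]$ be an even monic polynomial with all roots in $(-d,d)$. Then there are connected bipartite $d$-regular graphs $G$ of arbitrarily large girth such that
$$
\chi_G(t)=(t^2-d^2)\,P(t)\,Q(t),
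$$
where all roots of $Q$ lie in $(-2\sqrt{d-1},2\sqrt{d-1})$.
\end{theo}

This solves the exact form of the problem of Alon and Wei for bipartite graphs.

\begin{coro}\label{c:list}
Let $d>\mu_2\ge\dots\ge\mu_k\ge2\sqrt{d-1}$. This is the complete list of eigenvalues in $[2\sqrt{d-1},d)$ of some connected bipartite $d$-regular graph if and only if the following holds. Each $\mu_i$ is a totally real algebraic integer, and for each conjugate $\mu$ of $\mu_i$ with $|\mu|\ge2\sqrt{d-1}$, the number $|\mu|$ appears in the list as many times as $\mu_i$.
\end{coro}

It also identifies the values of the usual expansion parameter, and the eigenvalues of Ramanujan graphs, among all $d$-regular graphs.

\begin{coro}\label{c:lambda}
A number $\alpha\in[2\sqrt{d-1},d)$ equals $\lambda(G)$ for some connected $d$-regular graph $G$ if and only if it is an algebraic integer with all conjugates in $[-\alpha,\alpha]$. In this case $\lambda_2(G)=\lambda(G)=\alpha$ for infinitely many such graphs.
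\end{coro}

\begin{coro}\label{c:ram}
A number is a nontrivial eigenvalue of some $d$-regular Ramanujan graph if and only if it is an algebraic integer with all conjugates in $[-2\sqrt{d-1},2\sqrt{d-1}]$.
\end{coro}

The last statement is an analogue for graphs of the Honda--Tate theorem \cite{Ho}. When $q=d-1$ is a prime power, that theorem shows that the same numbers are exactly those of the form $\zeta+q/\zeta$, with $\zeta$ a Frobenius eigenvalue of an abelian variety over $\mathbb F_q$.

The method also applies to spectra that are not symmetric. At the bottom of the spectrum conjugation is again the only restriction.

\begin{theo}\label{t:bottom}
A number $\alpha\in(-d,-2\sqrt{d-1}]$ is the smallest eigenvalue of some $d$-regular graph if and only if it is an algebraic integer with all conjugates in $[\alpha,d)$. The graph can be chosen connected, of arbitrarily large girth, and so that each of its eigenvalues in $[-d,-2\sqrt{d-1}]$ is simple and conjugate to $\alpha$.
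\end{theo}

By taking disjoint unions one obtains all possible lists of eigenvalues in $(-d,-2\sqrt{d-1}]$. At the top we need a hypothesis on the negative roots.

\begin{theo}\label{t:top}
Let $P\in\Z[t]$ be monic with all roots in $(-d,d)$. Suppose that for every $\tau>2\sqrt{d-1}$ the number of its roots in $(-d,-\tau]$ is at most one more than the number in $[\tau,d)$, counting multiplicities. Then there are connected $d$-regular graphs $G$ of arbitrarily large girth with $\chi_G(t)=(t-d)P(t)Q(t)$, where all roots of $Q$ are smaller than $2\sqrt{d-1}$.
\end{theo}

Some hypothesis is necessary, because two very negative eigenvalues force a large positive one. For real $t$ with $|t|\ge2\sqrt{d-1}$, let $\theta(t)$ be the root of $\theta^2-t\theta+(d-1)$ of largest absolute value.

\begin{theo}\label{t:second}
Let $\alpha\in(2\sqrt{d-1},d)$ be an algebraic integer with all conjugates in $(-d,\alpha]$.
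\begin{enumerate}
\item If $\theta(\beta)\theta(\beta')<(d-1)\theta(\alpha)$ for every two distinct conjugates $\beta,\beta'<-2\sqrt{d-1}$, then $\alpha=\lambda_2(G)$ for infinitely many $d$-regular graphs $G$.
\item If $\alpha$ has two conjugates smaller than $-d+(d-\alpha)/6$, then there is no such graph.
\end{enumerate}
\end{theo}

The two parts leave a gap, and we do not obtain a full description of the values of $\lambda_2$ for non-bipartite graphs.

The proofs have two steps. In the first we find finitely many local configurations of an eigenvector with values in a lattice, together with frequencies that allow them to be glued into a finite graph. Every gluing has the prescribed eigenvalues. The frequencies define a non-backtracking matrix, and the main difficulty is to keep this matrix free of unwanted large eigenvalues. We achieve this by rounding a continuous model built from the martingale of Kesten and Stigum \cite{KSt}. In the second step we show that some gluing then has no unwanted eigenvalues either. This uses the interlacing families of Marcus, Spielman and Srivastava \cite{MSS4}, and an asymptotic formula for the expected characteristic polynomial that remains valid at the point $2\sqrt{d-1}$ itself.

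Section 2 states the two steps as lemmas and derives the results above from them. The lemmas are proved in Sections 3 and 4, and Section 5 contains some remarks. From now on $q=d-1$, and eigenvalues are counted with algebraic multiplicity.

\section{Proofs of the main results}

\subsection{Star systems}

Fix $\sigma\in\{1,2\}$, where $\sigma=2$ is the bipartite case. The letter $\eps$ always ranges over the solutions of $\eps^\sigma=1$. Fix $\alpha_1,\dots,\alpha_m\in(-d,d)$ with $m\ge1$, and put
$$
\Lambda=\mathrm{diag}(\alpha_1,\dots,\alpha_m),\qquad
F(t)=\prod_\eps\Big[(t-\eps d)\prod_{l=1}^m(t-\eps\alpha_l)\Big].
$$

Consider a set of \emph{types} with an involution $e\mapsto\bar e$, which may have fixed points. Each type has a \emph{side} $j(e)\in\Z/\sigma\Z$ and a \emph{value} $x(e)\in\R^m$, where $j(\bar e)=j(e)+1$. Write $y(e)=x(\bar e)$. A type describes a directed edge, and $x(e),y(e)$ are the values at its tail and head. A \emph{star} is a $d$-tuple $s=(s_1,\dots,s_d)$ of types with a common side and a common value $x$, such that
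\begin{equation}\label{e:star}
y(s_1)+\dots+y(s_d)=\Lambda x .
\end{equation}
For a finitely supported real function $\nu$ on stars define
$$
\mu_\nu(e)=\sum_s\nu(s)\,|\{i:s_i=e\}|,\qquad
\kappa_\nu(e,e')=\sum_s\nu(s)\,|\{(i,i'):i\ne i',\ s_i=\bar e,\ s_{i'}=e'\}|.
$$
A \emph{star system} is a finite set of types together with a function $\nu\ge0$ such that
\begin{enumerate}
\item $\mu_\nu(e)=\mu_\nu(\bar e)>0$ for every type $e$, and
\item the $\sigma(2m+1)$ functions $\eps^{j(e)}$, $\eps^{j(e)}x_l(e)$, $\eps^{j(e)}y_l(e)$ are linearly independent.
\end{enumerate}
Its \emph{matrix} is $B(e,e')=\kappa_\nu(e,e')/\mu_\nu(e)$. This is a nonnegative matrix with row sums $q$. It multiplies the function $\eps^j$ by $\eps q$. By \eqref{e:star} it maps $X=\eps^jx_l$ to $\eps qY$, and $Y=\eps^jy_l$ to $\eps(\alpha_lY-X)$. Therefore $\det(\zeta-B)$ is divisible by
\begin{equation}\label{e:forced}
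\prod_\eps\Big[(\zeta-\eps q)\prod_{l=1}^m(\zeta^2-\eps\alpha_l\zeta+q)\Big].
\end{equation}
We call the roots of \eqref{e:forced} the \emph{forced} eigenvalues of the system, and the roots of the quotient its \emph{free} eigenvalues.

In the next two lemmas $I$ is a half-line $[\tau,\infty)$ or $(-\infty,-\tau]$ with $\tau\ge\sqrt q$, and $I^*$ is the half-line $\{\zeta+q/\zeta:\zeta\in I\}$.

\begin{lemma}\label{l:graph}
Suppose that some star system has no free eigenvalue in $I$. Then there are $d$-regular graphs $G$ of arbitrarily large girth, bipartite if $\sigma=2$, such that $\chi_G=FQ$ and $Q$ has no root in $I^*$.
\end{lemma}

Number the $\alpha_l$ so that $|\alpha_l|>2\sqrt q$ exactly for $l\le k$, where $k\ge0$, and put $\theta_l=\theta(\alpha_l)$ for $l\le k$. Thus $\sqrt q<|\theta_l|<q$.

\begin{lemma}\label{l:system}
Suppose that there are full rank lattices $\Gamma_j\subset\R^m$, $j\in\Z/\sigma\Z$, with $\Lambda\Gamma_j\subset\Gamma_{j+1}$. Let $\Pi$ be a reversible stochastic matrix with positive entries whose eigenvalues are $1,\theta_1/q,\dots,\theta_k/q$ and some further numbers, called spare. If $\eps q\rho\notin I$ for every spare eigenvalue $\rho$ and every $\eps$, then there is a star system with no free eigenvalue in $I$.
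\end{lemma}

\subsection{Deducing the theorems}

The lattices come from the following observation. If the $\alpha_l$ are the roots of a monic integer polynomial, then $\Lambda$ is similar over $\R$ to an integer matrix, namely the direct sum of the companion matrices of the irreducible factors. Hence $\Lambda$ maps some lattice into itself. The matrices $\Pi$ are supplied by the next claim.

\begin{claim}\label{cl:pi}
Let $1>\rho_1\ge\dots\ge\rho_r>0$, let $|\rho'_0|<1$, and let $|\rho_i'|\le\rho_i$ for $1\le i\le r$, all these numbers being real. Then some reversible stochastic matrix with positive entries has eigenvalues $1,\rho_1,\dots,\rho_r,\rho_0',\dots,\rho'_r$.
\end{claim}

\begin{proof}
Take a positive probability measure on $\{0,\dots,r\}$ in which the mass of $0$ exceeds $|\rho'_0|$. For $0\le i\le r$ let $E_i$ be the conditional expectation for the partition into $\{1\},\dots,\{i\}$ and the rest. Put $\rho_0=1$, $\rho_{r+1}=0$ and $\Pi_0=\sum_i(\rho_i-\rho_{i+1})E_i$. This matrix is reversible and stochastic, and its entries are positive. The $E_i$ are nested projections of ranks $i+1$, so its eigenvalues are $\rho_0,\dots,\rho_r$. Moreover $\Pi_0(i,i)>|\rho_i'|$ for all $i$. With $D=\mathrm{diag}(\rho_0',\dots,\rho_r')$, the required matrix is
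$$
\frac12\begin{pmatrix}\Pi_0+D&\Pi_0-D\\ \Pi_0-D&\Pi_0+D\end{pmatrix}.
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $P=1$, replace it by $t^2$. Write $P(t)=\prod_l(t^2-\alpha_l^2)$ with $\alpha_l\ge0$, and let $\sigma=2$. Then $F=(t^2-d^2)P$. On the coordinates with $\alpha_l\neq0$ choose a lattice $\Gamma_0$ with $\Lambda^2\Gamma_0\subset\Gamma_0$, and let $\Gamma_1=\Lambda\Gamma_0$. On each remaining coordinate use $\Z$ for both sides. Apply Claim \ref{cl:pi} with the numbers $\theta_l/q$ as the $\rho_i$ and with all $\rho_i'=0$. All spare eigenvalues vanish, so Lemmas \ref{l:system} and \ref{l:graph} apply with $I=[\sqrt q,\infty)$. The roots of $Q$ are smaller than $2\sqrt q$, and they are symmetric about $0$ since $G$ is bipartite. The eigenvalue $d$ is simple, so $G$ is connected.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:list}, \ref{c:lambda} and \ref{c:ram}]
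The conditions are necessary, since conjugate numbers have the same multiplicity as roots of $\chi_G$, and bipartite graphs have symmetric spectra. For a totally real algebraic integer $\alpha$, let $P_\alpha(t)$ be the minimal polynomial of $\alpha^2$ evaluated at $t^2$. Its roots are the conjugates of $\alpha$ and their negatives, and they are simple if $\alpha\ne0$. Corollaries \ref{c:lambda} and \ref{c:ram} follow from Theorem \ref{t:main} with $P=P_\alpha$. For Corollary \ref{c:list} take the product of the distinct polynomials among the $P_{\mu_i}$, each raised to the multiplicity of $\mu_i$ in the list.
\end{proof}

In the remaining proofs $\sigma=1$.

\begin{proof}[Proof of Theorem \ref{t:bottom}]
Necessity is clear. For sufficiency let the $\alpha_l$ be the conjugates of $\alpha$. In Claim \ref{cl:pi} take the numbers $|\theta_l|/q$ as the $\rho_i$. Put $\rho_i'=-\rho_i$ if $\rho_i$ comes from a negative $\theta_l$, and let the other $\rho'_i$ be $0$. The spare eigenvalues are nonnegative, so the two lemmas apply with $I=(-\infty,-\sqrt q]$. Take a connected component of the resulting graph that has $\alpha$ as an eigenvalue.
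\end{proof}

\begin{proof}[Proof of Theorem \ref{t:top}]
If $P=1$, replace it by $t$. Let the $\alpha_l$ be the roots of $P$. Take the positive numbers $\theta_l/q$ as the $\rho_i$. Take the negative ones, in non-increasing order of absolute value and followed by zeros, as $\rho_0',\rho_1',\dots$. The hypothesis says exactly that Claim \ref{cl:pi} applies. Now use the two lemmas with $I=[\sqrt q,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:second}]
For the first part let the $\alpha_l$ be the conjugates of $\alpha$. Let $\Pi$ be the tensor product, over $l\le k$, of the symmetric stochastic $2\times2$ matrices with eigenvalues $1$ and $\theta_l/q$. A spare eigenvalue is a product of at least two of the numbers $\theta_l/q$. If it is positive then it has a positive factor or two negative factors, and in both cases it is smaller than $\theta(\alpha)/q$. Apply the two lemmas with $I=[\theta(\alpha),\infty)$.

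For the second part we show that every $d$-regular graph satisfies
$$
d-\lambda_2\le6(d+\lambda_{n-1}).
$$
Use the inner product of the uniform probability measure on the vertices, and let $f_1,f_2$ be orthonormal eigenvectors of the adjacency matrix $A$ for $\lambda_n,\lambda_{n-1}$. By averaging over $\vartheta$, some $f=f_1\cos\vartheta+f_2\sin\vartheta$ satisfies $\E|f|\le\frac2\pi\E(f_1^2+f_2^2)^{1/2}\le2\sqrt2/\pi$. Then
$$
-\lambda_{n-1}\le-\langle Af,f\rangle\le\langle A|f|,|f|\rangle\le d-(d-\lambda_2)(1-8/\pi^2),
$$
and $1-8/\pi^2>1/6$.
\end{proof}

\section{Graphs with prescribed stars}

In this section we prove Lemma \ref{l:graph}. The random graph used is a configuration model with types, as in \cite{BC}. Non-backtracking matrices are known to govern the outlying eigenvalues of related models, see \cite{BLM}.

\subsection{A random graph}

We first modify the star system. The equations $\mu_\nu(e)=\mu_\nu(\bar e)$ are linear with integer coefficients, so $\nu$ can be approximated by rational solutions with the same support. The free eigenvalues depend continuously on $\nu$ and $I$ is closed. After scaling we may thus assume that $\nu$ is integer valued.

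Next, given $g$, fix a connected non-bipartite $D$-regular Ramanujan graph $X$ with $D>q^2+1$ and girth at least $g$. Such graphs exist by \cite{LPS}. Replace the types by pairs $(e,e_X)$, where $e_X$ is a directed edge of $X$. Reverse pairs coordinatewise, and take the side and value from $e$. Give a star the weight $\nu(s)$ if its first coordinates form $s$ and its second coordinates are distinct edges with a common tail, and weight $0$ otherwise. The new matrix is $B\otimes B_X/(D-1)$, where $B_X$ is the non-backtracking matrix of $X$. By the Ihara--Bass formula, $D-1$ is a simple eigenvalue of $B_X$ and the others have absolute value at most $\sqrt{D-1}$. So the additional free eigenvalues have absolute value less than $1$. We keep the notation $\nu,B$ for the new system and write $\mu=\mu_\nu$. Now no type is its own reverse.

Let $n$ be a large integer. For each star $s$ take $n\nu(s)$ vertices, each having $d$ half-edges of types $s_1,\dots,s_d$. For each pair $\{e,\bar e\}$ independently, match the $n\mu(e)$ half-edges of type $e$ to those of type $\bar e$ uniformly at random. Let $G$ be the resulting $d$-regular graph and $A$ its adjacency matrix.

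Every outcome has a locally injective homomorphism to $X$, so it is simple and has girth at least $g$. It is bipartite if $\sigma=2$. Each vertex $v$ has a side $j(v)$ and a value $x(v)$. By \eqref{e:star}, the linearly independent functions $\eps^{j(v)}$ and $\eps^{j(v)}x_l(v)$ are eigenvectors of $A$ with eigenvalues $\eps d$ and $\eps\alpha_l$. Therefore $\chi_G=FQ_G$ for a monic polynomial $Q_G$.

\subsection{The expected characteristic polynomial}

Let $M_H(t)=\sum_i(-1)^im_i(H)t^{|V(H)|-2i}$ be the matching polynomial of a graph $H$, where $m_i(H)$ is the number of matchings with $i$ edges. Throughout this subsection $2\sqrt q\le|t|\le d$ and $u=1/\theta(t)$, so that $t=1/u+qu$. All limits are as $n\to\infty$ and are uniform in $t$.

\begin{claim}\label{cl:match}
Fix $\ell$ and $i$. Let $U$ be a set of $\ell$ vertices. Specify $i$ disjoint pairs of half-edges at vertices of $U$, the two members of each pair having opposite types, and let $\mathcal A$ be the event that all these pairs are matched. Then
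$$
\frac{\E[M_{G-U}(t)\mid\mathcal A]}{\E M_G(t)}\longrightarrow u^\ell(1-u^2)^{i-\ell}.
$$
\end{claim}

\begin{proof}
Matching polynomials are even or odd, so we may assume that $t>0$. We use the argument of Heilmann and Lieb \cite{HL}. For a graph $H$ of maximum degree at most $d$, put $R(H,v)=M_{H-v}(t)/M_H(t)$. Then
$$
1/R(H,v)=t-\sum_{w\sim v}R(H-v,w).
$$
By induction $M_H(t)>0$ and
\begin{equation}\label{e:R}
\frac1t\le R(H,v)\le\frac1{t-du}=\frac u{1-u^2},\qquad\text{and}\qquad R(H,v)\le u\ \text{ if }\deg v\le q .
\end{equation}
Define $u_0=0$ and $u_{r+1}=1/(t-qu_r)$. Then $u_r$ increases to $u$, uniformly in $t$ by Dini's theorem. If $v$ is the root of a complete $q$-ary tree of depth $r$ in $H$, the recursion gives $R(H,v)\ge u_r$. If $v$ has $d$ neighbors that are roots of such trees in $H-v$, it gives $R(H,v)\ge1/(t-du_r)$. Thus both upper bounds in \eqref{e:R} are nearly attained when $r$ is large.

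Construct $G'$ from $G$ by going over the specified pairs in turn. If a pair is not matched, match its two members to each other, and match their former partners to each other. Then $G'$ is distributed as $G$ conditioned on $\mathcal A$. The two graphs agree after deleting $U$ and its neighbors in $G$. By \eqref{e:R}, the ratios $M_{G'}/M_G$ and $M_{G'-U}/M_G$ are therefore bounded.

Let $\mathbb P^*$ be the distribution that gives each outcome a probability proportional to $M_G(t)$. The ratio in the claim equals $\E^*[M_{G'-U}/M_G]$. Also $\mathbb P^*(\mathcal A)=\mathbb P(\mathcal A)\,\E M_{G'}/\E M_G=O(n^{-i})$, and this bound holds for any bounded set of specified pairs.

Fix $r$. If the balls of radius $r+1$ around the vertices of $U$ are not disjoint trees, then for some bounded $i'$ the graph has a subgraph with $i'$ edges and at most $i'-1$ vertices outside $U$. By the union bound this has $\mathbb P^*$-probability $O(1/n)$. Otherwise, $G'-U$ is obtained from $G$ by deleting the $\ell$ vertices of $U$ and then adding $i$ disjoint edges between their former neighbors. Each deletion multiplies the matching polynomial by $u/(1-u^2)+o_r(1)$. Adding an edge $ww'$ to a graph $H$ multiplies it by $1-R(H,w)R(H-w,w')$, which here is $1-u^2+o_r(1)$. Let $n\to\infty$ and then $r\to\infty$.
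\end{proof}

\begin{claim}\label{cl:char}
Let $Y$ be a matrix indexed by the vertices such that $nY(v,v')$ is a fixed function of the stars of $v$ and $v'$. Then $\E\det(t-A-Y)/\E M_G(t)$ converges uniformly. For $Y=0$ the limit is $\det(1-uB)$.
\end{claim}

\begin{proof}
Expand the determinant. Each term corresponds to a permutation in which every vertex $v$ is idle (with a factor $t$), moves along an edge of $G$ (with a factor $-1$), or jumps to a vertex $v'$ (with a factor $-Y(v,v')$). The rank of $Y$ is at most the number $r$ of stars. The terms with more than $r$ jumps cancel, since they can be grouped into multiples of minors of $Y$ of order greater than $r$.

Call a move \emph{single} if its edge is not also used in the opposite direction. The type of a move is the type of its outgoing half-edge. Suppose that a term has two single moves of the same type. Using fixed orderings, choose the first such type and the first two outgoing half-edges of single moves of that type, and exchange their partners. This gives a term for another, equally likely, outcome. The outgoing half-edges of the single moves remain the same, and the permutation is multiplied by a transposition. We have thus defined a sign reversing involution, and all such terms cancel in expectation.

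Every remaining term consists of a pattern on a vertex set $U$ and a matching of $G-U$. Here a \emph{pattern} is a collection of disjoint directed cycles made of at most $r$ jumps and of single moves of distinct types, with the two half-edges of each move specified. In particular $|U|$ is bounded. Consequently
$$
\E\det(t-A-Y)=\sum_{\text{patterns}}(-1)^{\#\text{cycles}}\Big(\prod_{\text{jumps}}Y(v,v')\Big)\,\mathbb P(\mathcal A)\,\E[M_{G-U}(t)\mid\mathcal A],
$$
where $\mathcal A$ is the event that the edges of the pattern are present.

Up to permuting vertices with the same star, there are finitely many classes of patterns. Consider a class with $\ell$ vertices and $i$ moves. Its size is asymptotic to a constant times $n^\ell$, the probability $\mathbb P(\mathcal A)$ is asymptotic to a constant times $n^{-i}$, and the product over the jumps is a constant times $n^{i-\ell}$. Convergence now follows from Claim \ref{cl:match}.

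If $Y=0$ then $i=\ell$, and the limit in Claim \ref{cl:match} is $u^\ell$. In a cycle, a move of type $e$ is present with probability $(1+o(1))/(n\mu(e))$. There are $(1+o(1))n\kappa_\nu(e,e')$ choices for the vertex and the two half-edges between this move and a following move of type $e'$. So the limit is the sum, over all collections of disjoint directed cycles on the set of types, of $(-1)^{\#\text{cycles}}\prod uB(e,e')$, the product being over the steps of the cycles. This is $\det(1-uB)$.
\end{proof}

\subsection{Proof of Lemma \ref{l:graph}}

We first show that $\E Q_G$ has no root in $I^*$ when $n$ is large. Let $Z$ be the orthogonal projection onto the span of the eigenvectors $\eps^{j(v)}$ and $\eps^{j(v)}x_l(v)$. These depend only on the star of $v$, so Claim \ref{cl:char} applies to $Y=-3dZ$. We have
$$
\det(t-A+3dZ)=F(t+3d)\,Q_G(t),
$$
and $F(t+3d)\ne0$ for $|t|\le d$. Hence $\E Q_G/\E M_G$ converges uniformly for $2\sqrt q\le|t|\le d$, and the limit is continuous. By the case $Y=0$, the limit equals $\det(1-uB)/F(t)$ wherever $F(t)\ne0$. Since $t-\alpha=(1-\alpha u+qu^2)/u$ and $t-\eps d=(1-\eps u)(1-\eps qu)/u$, formula \eqref{e:forced} and continuity show that the limit is everywhere equal to
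$$
\frac{u^{\sigma(m+1)}}{1-u^\sigma}\prod_{\zeta\text{ free}}(1-u\zeta).
$$
For $t\in I^*$ we have $1/u\in I$, so this is nonzero. Thus $\E Q_G$ has no root in $I^*\cap[-d,d]$ for large $n$. It has no real root outside $[-d,d]$, since all the $Q_G$ have the same sign at each such point.

To pass to a single graph we use three facts from \cite[Sections 2 and 3]{MSS4}. A \emph{random swap} is a random permutation matrix that equals a fixed transposition with some probability in $[0,1]$, and is the identity otherwise.
\begin{enumerate}
\item A uniformly random permutation matrix is a product of independent random swaps.
\item If $A_i$ are real symmetric matrices and $R_i$ are products of random swaps, all independent, then $\E\det(t-\sum_iR_iA_iR_i^T)$ has only real roots.
\item If all convex combinations of two monic polynomials of the same degree have only real roots, then the largest root of any such combination lies between the largest roots of the two polynomials. The same holds for the smallest root.
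\end{enumerate}
Let $S$ be the incidence matrix of vertices and half-edges, and let $J$ be the symmetric permutation matrix of the matching of the half-edges. Then $A=SJS^T$ and $SS^T=d\cdot\mathrm{Id}$. Moreover $J=\sum R_eJ_eR_e^T$, with one term for each pair $\{e,\bar e\}$, where $J_e$ is a fixed matching between the two classes and $R_e$ is a uniformly random permutation of the half-edges of type $e$. Write each $R_e$ as a product of random swaps. If $Z'$ is the orthogonal projection onto $\ker S$, then
$$
\det(t-A)=\lim_{\xi\to\infty}\xi^{-\dim\ker S}\det(t-dJ+\xi Z').
$$
Apply the second fact, treating $-\xi Z'$ as an additional deterministic summand. By Hurwitz's theorem $\E\chi_G$, and hence $\E Q_G$, has only real roots, whatever probabilities are assigned to the swaps.

By the third fact we can now fix the swaps one at a time, without increasing the largest root of $\E Q_G$ if $I$ is the positive half-line, or without decreasing its smallest root if $I$ is the negative one. At the end we have an outcome $G$ for which $Q_G$ has no root in $I^*$. \qed

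\section{Star systems with prescribed eigenvalues}

In this section we prove Lemma \ref{l:system}. Let $\Sigma$ be the set of states of $\Pi$ and put $\Theta=\mathrm{diag}(\theta_1,\dots,\theta_k)$. For $x\in\R^m$ let $x^\circ\in\R^k$ consist of its first $k$ coordinates. If $k=0$, all objects defined on $\R^k$ are simply omitted. The letters $C$ and $\delta$ denote positive constants that may change from line to line.

\subsection{A continuous model}

For the coordinates $l>k$ we use the Gaussian waves on the regular tree \cite{El}. They are not suitable for $l\le k$, as their squares may produce additional large eigenvalues. We use the Kesten--Stigum martingale instead.

\begin{lemma}\label{l:dens}
There are everywhere positive Schwartz probability densities $p_a$ on $\R^k$, $a\in\Sigma$, with $p_a(g)\le Ce^{-\delta|g|^2}$ and the following property. Choose $a_1,\dots,a_q$ independently from $\Pi(a,\cdot)$, and then choose $g_i$ independently from $p_{a_i}$. Then $\Theta^{-1}(g_1+\dots+g_q)$ has density $p_a$.
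\end{lemma}

\begin{proof}
Let the coordinates of $h:\Sigma\to\R^k$ be linearly independent eigenvectors of $\Pi$ for the eigenvalues $\theta_l/q$. On the infinite $q$-ary tree give the root the state $a$, and choose the state $a_v$ of every other vertex from that of its parent according to $\Pi$. Then $W_r=\Theta^{-r}\sum_{|v|=r}h(a_v)$ is a martingale. Its $r$-th increment is $\Theta^{-r}$ times a sum of $q^r$ bounded, conditionally independent terms of mean zero. Since $\theta_l^2>q$, Hoeffding's lemma shows that it converges to a limit $W$ with $\mathbb P(|W|>R)\le Ce^{-\delta R^2}$. Splitting the tree at the root gives the stated recursion for the laws of these limits.

Let $\Phi(\xi)$ be the maximum over $a$ of the absolute value of the characteristic function of $W$. The recursion gives $\Phi(\Theta\xi)\le\Phi(\xi)^q$. No nontrivial combination of the coordinates of $h$ is constant, and $\Pi$ has positive entries. So $W_1$, and hence $W$, has a nonsingular covariance matrix. It follows that $\Phi(\xi)<1$ for small $\xi\ne0$, and then for all $\xi\neq0$. In particular $\Phi\le e^{-\delta}$ for $1\le|\xi|\le q$. Given $|\xi|\ge1$, let $r\ge0$ be minimal with $|\Theta^{-r}\xi|\le q$. As $|\theta_l|<q$, we have $|\Theta^{-r}\xi|\ge1$ and $q^{r+1}\ge|\xi|$. Therefore $\Phi(\xi)\le e^{-\delta q^r}\le e^{-\delta|\xi|/q}$.

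Thus $W$ has a real analytic density $p_a$, all of whose derivatives are bounded. It is positive almost everywhere, and by the recursion, as $q\ge2$, it is positive everywhere. The tail bound and the bound on the gradient give $p_a(g)\le Ce^{-\delta|g|^2}$. Finally, a rapidly decreasing function with bounded derivatives of all orders is Schwartz, by the Landau--Kolmogorov inequalities.
\end{proof}

We now define a random solution $(x,y_1,\dots,y_d)$ of \eqref{e:star}. Choose a state $a$ from the stationary distribution of $\Pi$, states $a_1,\dots,a_d$ independently from $\Pi(a,\cdot)$, and then $g_i$ independently from $p_{a_i}$. Put
$$
x^\circ=(\Theta-\Theta^{-1})^{-1}\sum_{i=1}^dg_i,\qquad y_i^\circ=g_i+\Theta^{-1}x^\circ .
$$
Then $\sum_iy_i^\circ=(\Theta+q\Theta^{-1})x^\circ$, as required, and
\begin{equation}\label{e:two}
y_i^\circ-\Theta^{-1}x^\circ=g_i,\qquad x^\circ-\Theta^{-1}y_i^\circ=\Theta^{-1}\sum_{i'\ne i}g_{i'} .
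\end{equation}
Each coordinate $l>k$ is chosen independently of everything else. Let $x_l$ be a standard Gaussian, and let the $l$-th coordinates of the $y_i$ be $\alpha_lx_l/d+\xi_i$. Here $(\xi_1,\dots,\xi_d)$ is independent of $x_l$, and is the centered exchangeable Gaussian vector with sum $0$ and variances $1-\alpha_l^2/d^2$.

Let $f$ be the joint density of the states and of $(x,y_1,\dots,y_q)$. It is a positive Schwartz function of the continuous variables, and it is invariant under permutations of the $d$ pairs $(a_i,y_i)$.

Consider all types $e=(j,a,x,b,y)$ with $j\in\Z/\sigma\Z$, $a,b\in\Sigma$ and $x,y\in\R^m$. Put $\bar e=(j+1,b,y,a,x)$ and $|e|=|x|+|y|$. Let $f_1(e)$ be the density of $(a,x,a_1,y_1)$ at $(a,x,b,y)$. By \eqref{e:two} and Lemma \ref{l:dens}, given the two states, the vectors $x^\circ-\Theta^{-1}y^\circ$ and $y^\circ-\Theta^{-1}x^\circ$ are independent with densities $p_a$ and $p_b$. For $l>k$ the pair $(x_l,y_l)$ is a nondegenerate Gaussian with equal variances. As $\Pi$ is reversible, we get
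\begin{equation}\label{e:f1}
f_1(e)=f_1(\bar e),\qquad f_1(e)\le Ce^{-\delta|e|^2},\qquad f_1(e)\le Cp_b(y^\circ-\Theta^{-1}x^\circ).
\end{equation}

Let $e'=(j+1,b,y,c,z)$ be a type that follows $e$. Let $T(e,e')$ be the conditional density that the second neighbor in the random star is $(c,z)$, given that the center is $(b,y)$ and the first neighbor is $(a,x)$. Define $\eta\in\R^m$ by
$$
\eta^\circ=(\Theta+\Theta^{-1})y^\circ-x^\circ-z^\circ,\qquad
\eta_l=z_l-(\alpha_ly_l-x_l)/q\quad(l>k).
$$
In this star $g_1=x^\circ-\Theta^{-1}y^\circ$, $g_2=z^\circ-\Theta^{-1}y^\circ$ and $\eta^\circ=g_3+\dots+g_d$, so that
\begin{equation}\label{e:g}
y^\circ-\Theta^{-1}x^\circ=\Theta^{-1}(g_2+\eta^\circ),\qquad y^\circ-\Theta^{-1}z^\circ=\Theta^{-1}(g_1+\eta^\circ).
\end{equation}
For $l>k$, the variable $\eta_l$ is a nondegenerate Gaussian independent of $(x_l,y_l)$. By Bayes' rule,
\begin{equation}\label{e:T}
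T(e,e')=\Pi(b,c)\,|\det\Theta|\;r_b(\eta)\;\frac{p_c(z^\circ-\Theta^{-1}y^\circ)}{p_b(y^\circ-\Theta^{-1}x^\circ)},
\end{equation}
where $r_b(\eta)\le Ce^{-\delta|\eta|^2}$ is the probability density of $\eta$ given the state $b$.

\subsection{The spectrum of the model}

Equip the space of types with the product of counting and Lebesgue measures. For a positive function $\psi$ on it, let $T_\psi$ be the operator on $L^2$ given by
$$
(T_\psi H)(e)=\sum_c\int qT(e,e')\frac{\psi(e')}{\psi(e)}H(e')\,dz .
$$
The \emph{$R$-tail} of such an operator is the part of the kernel with $\max(|e|,|e'|)>R$. We choose a weight that grows in the contracting directions and decays in the expanding ones, as is customary for transfer operators of hyperbolic maps \cite{BKL}.

The linear map
\begin{equation}\label{e:contract}
(x,y)\longmapsto\big(y,(\alpha y-x)/q\big)
\end{equation}
of $\R^2$ has eigenvalues $\zeta/q$, where $\zeta^2-\alpha\zeta+q=0$. For $|\alpha|<d$ these lie inside the unit disc, so the map is a strict contraction in some norm $\|\cdot\|_\alpha$. Put
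$$
\log\omega(e)=|x^\circ-\Theta^{-1}y^\circ|-|y^\circ-\Theta^{-1}x^\circ|+\sum_{l>k}\|(x_l,y_l)\|_{\alpha_l},
$$
$$
w(e)=\frac{\omega(e)}{p_b(y^\circ-\Theta^{-1}x^\circ)},\qquad \varphi=w^{1/2}f_1^{-1/4}.
$$
By \eqref{e:g},
$$
\log\frac{\omega(e')}{\omega(e)}\le C|\eta|-\delta\Big(|g_1|+|g_2|+\sum_{l>k}(|x_l|+|y_l|)\Big).
$$
The variables on the right determine $(x,y,z)$ linearly. So \eqref{e:T} gives
\begin{equation}\label{e:decay}
T(e,e')\frac{w(e')}{w(e)}\le Ce^{-\delta(|x|+|y|+|z|)} .
\end{equation}

We use two standard facts. First, by the Cauchy--Schwarz inequality, the pointwise geometric mean of two nonnegative kernels has operator norm at most the geometric mean of their norms. Second, the nonzero spectrum of a bounded operator with compact square consists of isolated eigenvalues of finite multiplicity, and these vary continuously, with multiplicities, under perturbations of small norm \cite[Section IV.3]{Ka}.

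\begin{lemma}\label{l:spec}
The operator $T_\varphi$ is bounded, its square is compact, and the norm of its $R$-tail tends to $0$ as $R\to\infty$. Its eigenvalues of absolute value at least $\sqrt q$ are the forced eigenvalues of such absolute value, together with the numbers $\eps q\rho$ of such absolute value, where $\rho$ is spare.
\end{lemma}

\begin{proof}
By \eqref{e:decay} and the Schur test, $T_w$ is bounded and its $R$-tail has norm at most $Ce^{-\delta R}$. Both marginals of $f_1(e)T(e,e')$ equal $f_1$, so the operator with weight $f_1^{-1/2}$ has norm at most $q$. The kernel of $T_\varphi$ is the geometric mean of these two kernels, which proves the assertions on boundedness and tails. After their $R$-tails are removed, $T_w$ and $T_\varphi$ become similar operators with Hilbert--Schmidt squares. Letting $R\to\infty$ shows that $T_\varphi$ has a compact square and the same nonzero eigenvalues as $T_w$.

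By \eqref{e:decay}, $T_w^2$ is Hilbert--Schmidt. For $\ell\ge4$ the operator $T_w^\ell$ is thus of trace class, and its trace is the integral of the product of the kernels over all closed sequences of $\ell$ types. The weights and the quotients in \eqref{e:T} cancel around the cycle. Let $x^{(i)}$, $i\in\Z/\ell\Z$, be the successive values, and change variables to the corresponding vectors $\eta^{(i)}$. In each coordinate this is, up to sign, the circulant map
$$
x^{(i)}\longmapsto x^{(i+1)}-(\gamma+\gamma')x^{(i)}+\gamma\gamma'x^{(i-1)},
$$
whose determinant has absolute value $|1-\gamma^\ell|\,|1-\gamma'^\ell|$. For $l\le k$ we have $\gamma=\theta_l$ and $\gamma'=1/\theta_l$. For $l>k$ the numbers $\gamma,\gamma'$ are the reciprocals of the two roots of $\zeta^2-\alpha_l\zeta+q$.

Let $\zeta_1,\dots,\zeta_{2m}$ consist of two copies of each $\theta_l$, $l\le k$, and of these two roots for each $l>k$. Since every $r_b$ has integral $1$, we obtain
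$$
\mathrm{tr}\,T_w^\ell=q^\ell\Big(\sum_\eps\eps^\ell\Big)\,\mathrm{tr}\,\Pi^\ell\prod_{i=1}^{2m}\frac1{1-\zeta_i^{-\ell}}\qquad(\ell\ge4).
$$
By Lidskii's theorem these are the power sums of the eigenvalues. They determine the nonzero eigenvalues, through the poles of their generating function. Hence the nonzero eigenvalues are the nonzero numbers among
$$
\eps q\rho\prod_i\zeta_i^{-n_i},
$$
where $\rho$ ranges over all eigenvalues of $\Pi$ and the $n_i$ over the nonnegative integers.

We have $|\zeta_i|\ge\sqrt q$, with equality exactly for the roots coming from $l>k$. All eigenvalues of $\Pi$ except the simple eigenvalue $1$ have absolute value less than $1$. So a number in the list has absolute value at least $\sqrt q$ only if all $n_i$ vanish, or if it is $\eps q/\zeta_i$ for a root $\zeta_i$ coming from $l>k$. Comparison with \eqref{e:forced} completes the proof.
\end{proof}

\subsection{Rounding the model}

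Fix a large constant $L$ and let $N\to\infty$. From now on, a constant $C$ in an exponent of $N$ depends on neither $L$ nor $N$, all estimates are for $N$ sufficiently large in terms of $L$, and $O(N^{-\infty})$ denotes a quantity that is uniformly $O(N^{-r})$ for every $r$.

A \emph{lattice type} is a type $(j,a,x,b,y)$ with $x\in\Gamma_j/N$ and $y\in\Gamma_{j+1}/N$. A \emph{lattice star} is a star of lattice types that all have the same first state $a$. Because $\Lambda\Gamma_j\subset\Gamma_{j+1}$, the vectors $x,y_1,\dots,y_q$ of a lattice star can be chosen freely in their lattices, and they determine $y_d$. This is the only arithmetic input.

Let $v_j=\Theta(N^{-m})$ be the covolume of $\Gamma_j/N$, where $\Theta(\cdot)$ denotes order of magnitude. The product $v=v_jv_{j+1}$ does not depend on $j$. Give a lattice star $s$ with side $j$ the weight $\nu_0(s)=v_jv_{j+1}^qf(s)/d$. The definitions of $\mu$ and $\kappa$ extend to this summable function. Since $f$ is Schwartz, Poisson summation gives, for a lattice type $e$ of side $j$ and a lattice type $e'$ following it,
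\begin{equation}\label{e:poisson}
\mu_{\nu_0}(e)=vf_1(e)+O(N^{-\infty}),\qquad
\kappa_{\nu_0}(e,e')=qv\,v_jf_1(e)T(e,e')+O(N^{-\infty}).
\end{equation}
Thus $\nu_0$ is very nearly balanced. In three steps we make it finitely supported and exactly balanced.

\medskip
\noindent{\bf Step 1: truncation.}
Call a lattice type \emph{heavy} if $f_1(e)\ge N^{-L}$. This property is preserved by reversal. By \eqref{e:f1}, heavy types satisfy $|e|=O(\sqrt{\log N})$. Let $\nu_1$ be the restriction of $\nu_0$ to the stars all of whose types are heavy. There are $O(N^{4m})$ lattice types with $|e|\le N$, and the stars containing a larger type have total weight $O(N^{-\infty})$. By \eqref{e:poisson}, the discarded weight is at most $N^{C-L}$. For heavy $e$ put
$$
\mu^*(e)=v\big(f_1(e)+N^{-L}\big),\qquad \Delta(e)=\mu^*(e)-\mu_{\nu_1}(e).
$$
Then $\mu^*(e)=\mu^*(\bar e)$, $\Delta(e)>0$ and $\sum_e\Delta(e)\le N^{C-L}$.

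\medskip
\noindent{\bf Step 2: trees.}
For each heavy $e=(j,a,x,b,y)$ we fill the deficit $\Delta(e)$ by a finite $q$-ary tree. Its root has side $j$, state $a$ and value $x$, and carries a dangling half-edge of type $e$. We regard $y$ as the value of the parent of the root. A vertex of value $x'$ whose parent has value $y'$ receives $q$ children on the next side, with arbitrary states. Their values are lattice points with sum $\Lambda x'-y'$, each within $O(1/N)$ of $(\Lambda x'-y')/q$.

Since \eqref{e:contract} is a contraction and $|e|\le N$, after $C\log N$ generations the values of every parent and child are at most $C_0/N$ in norm. Here $C_0$ depends on neither $L$ nor $N$. Stop at that point, and keep the edges to the last generation only as dangling half-edges, with their lattice types. Give each direction of every internal edge a new \emph{private} type, which has the appropriate side and value and is used nowhere else. The vertices of the tree define at most $N^C$ stars, and we give each of them the weight $\Delta(e)$.

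Let $\nu_2$ be the sum of $\nu_1$ and all these trees. Define the \emph{imbalance} of a function $\nu$ on stars to be $\partial\nu(e)=\mu_\nu(e)-\mu_\nu(\bar e)$. The private types are balanced, and $\nu_1$ together with the half-edges at the roots contributes exactly $\mu^*$. So $\partial\nu_2$ is supported on the lattice types with $|e|\le2C_0/N$, and its values are at most $N^{C-L}$ in absolute value.

\medskip
\noindent{\bf Step 3: correction near the origin.}
Consider all imbalances of finitely supported real functions on lattice stars, and let $\mathcal V$ be the subspace of those supported on $\{|e|\le2C_0/N\}$. Replacing the private types by the underlying lattice types shows that $\partial\nu_2\in\mathcal V$. After all values are multiplied by $N$, the space $\mathcal V$ does not depend on $N$, and it has finite dimension. Fix a basis of it and a preimage of each basis element. This yields a function $\nu_3$ on lattice stars with
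$$
\partial\nu_3=-\partial\nu_2,\qquad |\nu_3|\le N^{C-L},
$$
supported on stars whose types satisfy $|e|\le C_1/N$, for a fixed $C_1\ge2C_0$. Call the lattice types with $|e|\le C_1/N$ \emph{small}. As $f$ is positive and continuous, small types are heavy, and $\nu_1\ge\delta N^{-dm}$ on the support of $\nu_3$. Therefore $\nu=\nu_2+\nu_3$ is nonnegative when $L$ is large.

\medskip
The heavy and private types, with the function $\nu$, form a star system. The linear independence condition holds because all lattice types with $|e|\le1$ are heavy. Write $\mu=\mu_\nu$. On heavy types $\mu=\mu^*$, except for an error of at most $N^{C-L}$ on the small ones. In particular
\begin{equation}\label{e:mu}
\tfrac12vf_1(e)\le\mu(e)\le3vf_1(e),\qquad \mu_{\nu_1}(e)\le2\mu(e)\qquad(e\text{ heavy}).
\end{equation}

\subsection{Proof of Lemma \ref{l:system}}

Let $B$ be the matrix of this system. We show that its eigenvalues outside the unit disc converge to those of $T_\varphi$. Define the following matrices, indexed by the heavy types:
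$$
B_1(e,e')=\frac{\kappa_{\nu_1}(e,e')}{\mu(e)},\qquad B_\psi(e,e')=B_1(e,e')\frac{\psi(e')}{\psi(e)} .
$$
On heavy types $\omega=N^{o(1)}$, so by \eqref{e:f1}
\begin{equation}\label{e:w}
N^{-1}\le w(e)\le N/f_1(e)\le N^{L+1}.
\end{equation}

Associate with each lattice point a translate of a fundamental parallelepiped of its lattice, called its cell. Let $\mathcal B_N$ be the operator on $L^2$ of the same form as $T_\varphi$, whose kernel equals $B_\varphi(e,e')/v_j$ on the product of the cells of $x,y,z$, and vanishes when $e$ or $e'$ is not heavy. It acts as $B_\varphi$ on the step functions supported on cells of heavy types, and the range of its square consists of such functions. So it has the same nonzero eigenvalues as $B_\varphi$. For each fixed middle value $y$ it is an integral operator with a step kernel, from functions of $z$ to functions of $x$, and the cells of $x$ and $z$ have the same volume. So it also has the same norm as $B_\varphi$, and the same holds for any part of the matrix.

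\begin{claim}\label{cl:conv}
$\|\mathcal B_N-T_\varphi\|\to0$.
\end{claim}

\begin{proof}
On any bounded set of types, \eqref{e:poisson} and the bounds in the three steps show that the kernels converge uniformly, provided $L$ is large. In view of Lemma \ref{l:spec}, it remains to bound the $R$-tail of $B_\varphi$.

By \eqref{e:poisson}, \eqref{e:mu} and \eqref{e:w}, the entries of $B_w$ are at most
$$
2qv_jT(e,e')w(e')/w(e)+O(N^{-\infty}).
$$
By \eqref{e:decay}, all row and column sums of the $R$-tail of $B_w$, and hence its norm, are at most $Ce^{-\delta R}+o(1)$. For $\psi=f_1^{-1/2}$, the entries of $B_\psi$ are at most $C\kappa_{\nu_1}(e,e')/\sqrt{\mu(e)\mu(e')}$. The row and column sums of $\kappa_{\nu_1}$ are at most $2q\mu(e)$ and $2q\mu(e')$, so $\|B_\psi\|\le C$. Taking the geometric mean, the $R$-tail of $B_\varphi$ has norm at most $Ce^{-\delta R}+o(1)$.
\end{proof}

We next account for the trees and for $\nu_3$. The block of $B$ on the private types is nilpotent, since it describes non-backtracking walks in finite trees. Taking the Schur complement of this block, we find that for $\zeta\ne0$ the polynomial $\det(\zeta-B)$ is a power of $\zeta$ times
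$$
\det\big(\zeta-B_1-K(\zeta)\big).
$$
Here $\mu(e)K(\zeta)(e,e')$ is $\kappa_{\nu_3}(e,e')$ plus a sum over paths in the trees. The paths join a dangling half-edge of type $\bar e$ to a different dangling half-edge of type $e'$. A path with $i$ internal edges contributes $\zeta^{-i}$ times the weight of its tree. Thus for $|\zeta|\ge1$,
$$
|K(\zeta)(e,e')|\le N^{C-L}/\mu(e).
$$
Each tree has at most one dangling half-edge whose type is not small. So this entry vanishes unless $e$ or $e'$ is small.

By \eqref{e:mu} and \eqref{e:w}, both $\varphi$ and $1/(\mu\varphi)$ are at most $N^Cf_1^{-3/4}$. This is at most $N^{C+3L/4}$ on all heavy types, and at most $N^C$ on the small ones. Hence the matrix
$$
K_\varphi(\zeta)(e,e')=K(\zeta)(e,e')\,\varphi(e')/\varphi(e)
$$
has entries of absolute value at most $N^{C-L/4}$. It has at most $N^C$ rows. We now fix $L$ large enough, and conclude that $\|K_\varphi(\zeta)\|\to0$ uniformly for $|\zeta|\ge1$.

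Let $\zeta_0\in I\cap[-q,q]$. Take a circle around $\zeta_0$ that lies outside the unit disc, and is so small that the closed disc it bounds contains no eigenvalue of $T_\varphi$ other than possibly $\zeta_0$. By Claim \ref{cl:conv}, $\|(\zeta-B_\varphi)^{-1}\|$ is bounded on the circle for large $N$, and the number of eigenvalues of $B_\varphi$ inside it equals the multiplicity of $\zeta_0$ for $T_\varphi$. The functions $\det(\zeta-B_\varphi-\xi K_\varphi(\zeta))$, $0\le\xi\le1$, do not vanish on the circle. By the argument principle, $B$ has the same number of eigenvalues inside it as $B_\varphi$.

By Lemma \ref{l:spec} and the assumption on the spare eigenvalues, this number is the multiplicity of $\zeta_0$ as a forced eigenvalue. Therefore no free eigenvalue lies inside the circle. Finitely many such discs cover $I\cap[-q,q]$, and all eigenvalues of $B$ have absolute value at most $q$. So for large $N$ the system has no free eigenvalue in $I$. \qed

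\section{Remarks}

\begin{itemize}
\item The second part of Theorem \ref{t:second} is not vacuous. For large $d$ the cubic $(t+d-1)(t+d-3)(t-\lfloor d/2\rfloor)-1$ is irreducible, and has three real roots close to $-d+1$, $-d+3$ and $\lfloor d/2\rfloor$. Its largest root is not the second eigenvalue of any $d$-regular graph. Closing the gap in Theorem \ref{t:second} appears to require knowing the joint limit points of the top and bottom eigenvalues, a question that involves no arithmetic.

\item Interlacing controls one end of the spectrum at a time, which is why Theorem \ref{t:main} is restricted to bipartite graphs. It would be interesting to know whether the graphs in Corollary \ref{c:ram} can always be chosen non-bipartite. A positive answer would extend the existence theorem of \cite{HMY}.

\item The proofs give no useful bound on the number of vertices in terms of $d$ and $P$. They also say nothing about the location of the remaining eigenvalues inside the Ramanujan interval. Gaps inside this interval are studied by Koll\'ar and Sarnak \cite{KS}.
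\end{itemize}

\end{document}
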